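\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Conformal dimension and Loewner subgroups]{The conformal dimension of a hyperbolic group is carried by a combinatorially Loewner subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\Confdim}{Confdim}
\newcommand{\bdry}{\partial_\infty}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
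\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}
\begin{abstract}
We show that every Gromov hyperbolic group whose boundary has (Ahlfors regular) conformal dimension $Q>1$ contains a quasiconvex subgroup whose boundary has conformal dimension $Q$ and satisfies the combinatorial $Q$-Loewner property. No splitting, symmetry or attainment is assumed. Thus the boundary of the group is itself combinatorially Loewner unless a quasiconvex subgroup of infinite index has the same conformal dimension. We deduce that the conformal dimension of a hyperbolic group can be computed, to any precision, from a finite presentation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Pansu's conformal dimension \cite{Pan89}, in its Ahlfors regular form, assigns to a hyperbolic group $G$ the infimum $\Confdim\bdry G$ of the dimensions of Ahlfors regular spaces quasisymmetric to its boundary; see \cite{MT10}. When this infimum exceeds $1$ and is attained, Bonk and Kleiner \cite{BoK05} proved that the optimal metric is Loewner in the sense of Heinonen and Koskela \cite{HK98}. Quasiconformal analysis is then available on the boundary.

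Attainment often fails. Carrasco and Mackay \cite{CM22} proved that if $G$ splits over elementary subgroups and $\Confdim\bdry G>1$, then some vertex group has the same conformal dimension as $G$, and that this prevents attainment when the splitting is non-trivial. Elementary splittings are not the only obstruction: Bourdon and Kleiner \cite{BK15} found groups with Sierpi\'nski carpet boundary which fail even the \emph{combinatorial Loewner property} (CLP). This is a quasisymmetrically invariant discrete form of the Loewner property, introduced by Kleiner \cite{Kle06}; see Definition~\ref{def:clp}. Beyond the Loewner examples, it has been established for certain Coxeter groups \cite{BK13} and right-angled buildings \cite{Cla16}, by arguments which use their symmetries.

In this paper we identify where the conformal dimension comes from in an arbitrary hyperbolic group. We write $\Lambda H$ for the limit set of a subgroup $H$.

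\begin{theorem}\label{thm:main}
Let $G$ be a hyperbolic group with $Q=\Confdim\bdry G>1$. Then $G$ has a quasiconvex subgroup $H$ such that
\begin{enumerate}
\item $\Confdim\bdry H=Q$;
\item $\bdry H$ satisfies the combinatorial $Q$-Loewner property;
\item no countable set disconnects $\Lambda H$, and $\Lambda H\cap g\Lambda H$ is countable for every $g\in G\setminus H$.
\end{enumerate}
\end{theorem}

This is a combinatorial counterpart of the Bonk--Kleiner theorem with no attainment hypothesis. Passing to a subgroup is necessary, by the examples above. If $H$ has finite index then $\Lambda H=\bdry G$, so we obtain a general criterion.

\begin{corollary}\label{cor:criterion}
Let $G$ be a hyperbolic group with $\Confdim\bdry G>1$. If every quasiconvex subgroup of infinite index has smaller conformal dimension, then $\bdry G$ satisfies the CLP.
\end{corollary}

For Coxeter groups only finitely many subgroups need to be examined. Bourdon and Kleiner \cite[Theorem 1.1]{BK13} proved the second assertion below assuming, in addition, that distinct proper connected parabolic limit sets have totally disconnected intersections.

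\begin{corollary}\label{cor:coxeter}
If $G$ in Theorem~\ref{thm:main} is a Coxeter group, then $\Lambda H$ is the limit set of a parabolic subgroup. Hence if every proper connected parabolic limit set has conformal dimension less than $Q$, then $\bdry G$ satisfies the CLP.
\end{corollary}
\begin{proof}
Let $N$ be the countable set of points lying in two distinct translates of $\Lambda H$. The sets $g\Lambda H\setminus N$ are connected, and together with the remaining singletons they form a $G$-invariant partition of $\bdry G$. For any invariant partition of the boundary of a hyperbolic Coxeter group into connected sets, the closure of each part is a point or a parabolic limit set \cite[Sections 1.3 and 5]{BK13}.
\end{proof}

\begin{remark}
By (3), $H$ does not split over a finite or $2$-ended subgroup (see \cite{Bow98}), so it is elliptic in every elementary splitting of $G$. Theorem~\ref{thm:main} therefore contains the dimension formula of \cite{CM22}, which we do not use.
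\end{remark}

\begin{remark}
We do not claim that $\bdry H$ attains its conformal dimension. For general self-similar spaces the CLP does not imply attainment \cite{AEB}.
\end{remark}

\subsection{Computability of conformal dimension}
Upper bounds for conformal dimension can be certified at a finite scale, because combinatorial modulus is submultiplicative \cite{BK13,Car13}. For lower bounds one needs to concatenate families of curves at bounded cost. This is not possible in every boundary, but it is possible in $\bdry H$.

\begin{theorem}\label{thm:computable}
There is an algorithm which, given a finite presentation of an infinite hyperbolic group $G$ and a rational $\epsilon>0$, outputs a rational number within $\epsilon$ of $\Confdim\bdry G$.
\end{theorem}

\subsection{Idea of proof and toy example}
At the exponent $Q$ the boundary carries random continua which are well spread out at all scales. We call their laws \emph{diffuse}. They play the role of the curve families of Keith and Laakso \cite{KL04}, and are defined using packings, in the spirit of \cite{Pan89}. The continua in their supports form a closed $G$-invariant family, which we partition into classes whose members can be joined cheaply. The subgroup $H$ is the stabiliser of a class.

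The main difficulty is that the classes might accumulate on each other like the leaves of a lamination, and have trivial stabilisers. To see why this should not happen, let $G$ be free, and consider a closed invariant family of leafless subtrees of its Cayley tree, no two of which share a ray. Suppose that distinct members have arbitrarily long overlaps. Recentre at a leaf of the overlap, where the two trees differ, and take a limit: we find two distinct members sharing a ray. So overlaps are uniformly bounded, finitely many members pass through each vertex, and each member has a cocompact stabiliser. This is the classical argument that positively expansive homeomorphisms exist only on finite spaces.

In our setting the partition is not known to be closed, so distinct classes could merge in the limit. Entropy replaces this step. Along a stationary random path, the class is determined both by the past and by the future, so it carries only $o(n)$ bits about $n$ steps of the path. Two classes chosen independently given these steps must then overlap in a branching tree with positive probability, and this forces them to be equal.

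Once we have finiteness, we join continua by repeatedly filling gaps, as in \cite{BoK05} and \cite{BK13}. This gives quasiconvexity and the lower modulus bounds. For the upper bounds we choose the family to be minimal, and show that unbounded modulus would force exponential growth. This last step is modelled on the supermultiplicativity arguments of \cite{BK13}.

\subsection{Outline of paper}
Sections~\ref{sec:hulls} and \ref{sec:diffuse} introduce hulls and diffuse measures. Section~\ref{sec:finite} proves the finiteness theorem, which is applied in Section~\ref{sec:tight} to define the classes. Continua are joined in Section~\ref{sec:join}, the subgroup is found in Section~\ref{sec:subgroup}, and the proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:bounded}. Theorem~\ref{thm:computable} is proved in Section~\ref{sec:compute}.

\subsection{Notation}
The letter $C$ denotes constants which may change from line to line. The relation $A\preceq B$ means $A\leq CB$, and $A\asymp B$ means $A\preceq B\preceq A$. A \emph{continuum} is a compact connected set with more than one point. Entropy $\Ent$ and mutual information $\Inf$ are taken to base $2$.

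\section{Continua and their hulls}\label{sec:hulls}

Let $G$ be a non-elementary hyperbolic group with word metric $d_G$, and let $X=\bdry G$. Fix $\delta\geq1$ so that $(x|z)_g\geq\min\{(x|y)_g,(y|z)_g\}-\delta$ on $G\cup X$; we omit the base point when it is $1$. Give $X$ a visual metric $d\asymp a^{-(\cdot|\cdot)}$ of diameter $1$. It is doubling, and each element of $G$ acts on it by a bi-Lipschitz map.

For $g\in G$ put $r_g=a^{-|g|}$, choose $x_g\in X$ so that a geodesic ray from $1$ to $x_g$ passes uniformly close to $g$, and put $B_\lambda(g)=B(x_g,\lambda r_g)$. Up to a bounded error,
\begin{equation}\label{eq:base}
(x|y)_g=(x|y)+|g|-(x|g)-(y|g).
\end{equation}
We have the standard estimates
\begin{gather}
a^{(1|x)_g}\asymp 1+d(x,x_g)/r_g,\label{eq:shadow}\\
d(g^{-1}x,g^{-1}y)\asymp_{C(\lambda)} d(x,y)/r_g\quad\text{for }x,y\in B_\lambda(g).\label{eq:selfsim}
\end{gather}

Let $\cK$ be the space of continua in $X$ with the Hausdorff metric. For $\cS\subset\cK$ and $b>0$ let $\cS_b=\{\gamma\in\cS:\diam\gamma\geq b\}$. This is compact when $\cS$ is closed in $\cK$. For compact $A\subset X$ define
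\[
\Hull_bA=\{g\in G:\diam g^{-1}A\geq b\}.
\]
As $d(g^{-1}x,g^{-1}y)\asymp a^{-(x|y)_g}$, this set lies within distance $C(b)$ of the union of the geodesics with both ends in $A$. For small $b$ it contains any prescribed neighbourhood of that union. Fix a small $c>0$ and write $\Hull=\Hull_c$. We take $c$ small enough for Theorem~\ref{thm:kkc} below, and so that $\Hull A$ contains these geodesics and a tail of each ray asymptotic to one of them. Then for continua $\gamma,\gamma'$,
\begin{equation}\label{eq:accumulate}
\Hull\gamma\cap\Hull\gamma'\text{ accumulates at every point of }\gamma\cap\gamma'.
\end{equation}

We use the following without further comment. If $g\in\Hull_b\gamma$, then $\gamma$ meets $B_\lambda(g)$ and $\diam\gamma\geq r_g/\lambda$, with $\lambda=\lambda(b)$. Conversely, by \eqref{eq:selfsim}, a continuum with these two properties has $g\in\Hull_{b'}\gamma$, with $b'=b'(\lambda)$.

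\section{Conformal dimension and diffuse measures}\label{sec:diffuse}

\subsection{Combinatorial modulus}
Let $\cU_k$ be the cover of $X$ by the open balls of radius $a^{-k}$ centred on a maximal $a^{-k}$-separated set. For a \emph{weight} $\rho:\cU_k\to[0,\infty)$ and $\Gamma\subset\cK$, put
\[
\ell_\rho(\gamma)=\sum_{B\cap\gamma\neq\emptyset}\rho(B),\qquad
\Mod_p(\Gamma,k)=\inf\{\|\rho\|_p^p:\ell_\rho\geq1\text{ on }\Gamma\}.
\]
Here $p>1$, and $q$ denotes the conjugate exponent. For a probability measure $\mu$ on $\cK$ write $\theta_\mu(A)=\mu\{\gamma:\gamma\cap A\neq\emptyset\}$. Finite-dimensional duality gives
\begin{equation}\label{eq:dual}
\Mod_p(\Gamma,k)^{-1/p}=\max_{\|\rho\|_p\leq1}\min_{\gamma\in\Gamma}\ell_\rho(\gamma)
=\min_{\mu(\Gamma)=1}\|\theta_\mu\|_{\ell^q(\cU_k)},
\end{equation}
and the last minimum is attained by a finitely supported measure.

\begin{theorem}[Keith--Kleiner, Carrasco]\label{thm:kkc}
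Let $Q=\Confdim X$ and let $c$ be small enough. If $p<Q$ then $\liminf_k\Mod_p(\cK_c,k)>0$. If $p>Q$ then $\Mod_p(\cK_b,k)\to0$ for every $b>0$.
\end{theorem}

The first assertion holds already for paths, by \cite[Corollary 3.13]{Car13}; see \cite[Theorem 3.2]{CM22}. For the second, take a quasisymmetric Ahlfors regular metric of dimension less than $p$, and weight each ball by its diameter in that metric.

\begin{definition}[\cite{Kle06,BK13}]\label{def:clp}
A compact, arcwise connected, doubling space has the \emph{combinatorial $p$-Loewner property} if there are positive increasing functions $\phi,\psi$ on $(0,\infty)$, with $\psi(t)\to0$ as $t\to0$, such that the following holds. Let $A,A'$ be disjoint continua, let $r=\min\{\diam A,\diam A'\}$ and $\Delta=d(A,A')/r$, and let $\Gamma$ be the family of paths joining them. Then, whenever $a^{-k}\leq r$,
\[
\phi(1/\Delta)\leq\Mod_p(\Gamma,k)\leq\psi(1/\Delta).
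\]
\end{definition}

The property does not depend on $a$ or on the covers, and it is invariant under quasisymmetries \cite[Section 2]{BK13}.

\begin{lemma}\label{lem:rescale}
Let $\cS\subset\cK$ be $G$-invariant, let $a^{-k}\leq r\leq 1$, and put $j=\lfloor-\log_ar\rfloor$. If $\Gamma$ consists of the members of $\cS_r$ contained in $\bar B(x,2r)$, then
$\Mod_p(\Gamma,k)\leq C^p\Mod_p(\cS_c,k-j)$, with $C$ independent of $p,\cS,x,r,k$.
\end{lemma}
\begin{proof}
Each $\gamma\in\Gamma$ has some $g\in\Hull\gamma$ with $r_g\asymp r$ and $\bar B(x,2r)\subset B_C(g)$. There are boundedly many such $g$. Transport an admissible weight for $\cS_c$ by each of them, using \eqref{eq:selfsim} and doubling, and add the results.
\end{proof}

\subsection{Diffuse measures}
Let $K\geq1$. A finite family $\cA$ of non-empty open subsets of $X$ is \emph{$K$-separated} if $d(A,A')>K\max\{\diam A,\diam A'\}$ for distinct $A,A'\in\cA$.

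\begin{definition}
For a probability measure $\mu$ on $\cK$, let $E_K(\mu)$ be the supremum of $\|\theta_\mu\|_{\ell^q(\cA)}$ over all $K$-separated families $\cA$. We call $\mu$ \emph{diffuse} if $E_K(\mu)<\infty$ for some $K$.
\end{definition}

The function $E_K$ is lower semicontinuous. Diffuseness is preserved by conditioning on a set of positive measure. It is also preserved by quasisymmetries, since these pull back $K'$-separated families to $K$-separated ones when $K'$ is large.

\begin{lemma}\label{lem:diffuse}
Let $E=E_K(\mu)<\infty$.
\begin{enumerate}
\item $\|\theta_\mu\|_{\ell^q(\cU_k)}\leq C(K)E$ for every $k$.
\item If $\mu(\cK_r)=1$, then $\theta_\mu(B(x,a^{-n}r))\leq C(K)E\,n^{-1/q}$ for all $x\in X$ and $n\geq1$.
\item Any given countable set is missed by $\mu$-almost every continuum.
\end{enumerate}
\end{lemma}
\begin{proof}
By doubling, $\cU_k$ is a union of $C(K)$ families which are $K$-separated. This gives (1).

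A continuum in $\cK_r$ meeting $B=B(x,a^{-n}r)$ meets each sphere about $x$ of radius $4^{-j}r$, for $1\leq j\leq n\log_4a$. The $j$th sphere is covered by $C(K)$ balls of radius $4^{-j}r/10K$ centred on it, and one of them, $A_j$, has $\theta_\mu(A_j)\geq\theta_\mu(B)/C(K)$. The family $\{A_j\}$ is $K$-separated, which gives (2). Part (3) follows by conditioning on the sets $\cK_r$.
\end{proof}

A \emph{$K$-test function} on $\cK$ is a finite convex combination
\begin{equation}\label{eq:test}
\ell(\gamma)=\sum_jt_j\sum_{A\in\cA_j,\ A\cap\gamma\neq\emptyset}\rho_j(A),
\end{equation}
where each $\cA_j$ is $K$-separated, $\rho_j\geq0$ and $\|\rho_j\|_p\leq1$. Test functions are lower semicontinuous, monotone under inclusion and subadditive under unions. Since $E_K(\mu)=\sup_\ell\int\ell\,d\mu$, the minimax theorem \cite{Fan53} gives the following.

\begin{lemma}\label{lem:minimax}
A compact set $\Gamma\subset\cK$ carries a measure with $E_K\leq E$ if and only if $\min_\Gamma\ell\leq E$ for every $K$-test function $\ell$.
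\end{lemma}

\begin{proposition}\label{prop:exist}
Let $\cS\subset\cK$ be closed, $G$-invariant, and closed under passing to subcontinua.
\begin{enumerate}
\item If $\limsup_k\Mod_p(\cS_c,k)>0$, then $\cS_c$ carries a measure $\mu$ with $E_{K_0}(\mu)\leq E_0$, where $K_0,E_0$ do not depend on $p$ or $\cS$.
\item If these moduli are unbounded, we can choose $\mu$ and $k_l\to\infty$ so that $\Mod_p(U,k_l)\to\infty$ for each relatively open $U\subset\cS$ with $\mu(U)>0$.
\item If $p=\Confdim X>1$, then $\cK$ carries a diffuse measure.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $e_k=\Mod_p(\cS_c,k)^{-1/p}$, and let $\mu_k$ be a finitely supported minimiser in \eqref{eq:dual}. Choose $k_l\to\infty$ so that, for each fixed $j$, we have $e_{k_l}\leq2e_{k_l-j}$ for large $l$. If $\liminf e_k=0$, take the successive minima of $(e_k)$; otherwise take a sequence realising the lower limit. We may assume that $\mu_{k_l}$ converges weakly to some $\mu$.

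Let $r\leq c/4$ and let $j$ be as in Lemma~\ref{lem:rescale}. Each member of $\cS_c$ meeting $B(x,r)$ has a subcontinuum of diameter at least $r$ in $\bar B(x,2r)$. Condition $\mu_k$ on meeting $B(x,r)$ and pass to these subcontinua. Lemma~\ref{lem:rescale} and \eqref{eq:dual} give
\[
\big(\theta_{\mu_k}(B(x,r))\,e_{k-j}\big)^q\leq C^q\sum_{B\in\cU_k,\ B\cap\bar B(x,2r)\neq\emptyset}\theta_{\mu_k}(B)^q .
\]
Let $K_0=8/c$, and let $\cA$ be $K_0$-separated with at least two members. Apply this inequality for each $A\in\cA$, with $x\in A$ and $r=2\diam A$. The balls $\bar B(x,2r)$ are disjoint, so for large $k$ the right-hand sides add up to at most $C^qe_k^q$. Taking $k=k_l\to\infty$ gives $\|\theta_\mu\|_{\ell^q(\cA)}\leq2C$, proving (1).

In case (2) we have $e_{k_l}\to0$, and $\Mod_p(U,k_l)^{1/p}\geq\mu_{k_l}(U)/e_{k_l}$ by \eqref{eq:dual}. For (3), apply (1) to $\cK$ at exponents increasing to $\Confdim X$, using Theorem~\ref{thm:kkc}, and take a weak limit.
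\end{proof}

\section{A finiteness theorem for invariant families}\label{sec:finite}

This section does not involve modulus. For $\cC\subset\cK$ put $S(\cC)=\bigcup_{\gamma\in\cC}\Hull\gamma$.

\begin{theorem}\label{thm:finite}
Let $\cT\subset\cK$ be closed and $G$-invariant, with a $G$-invariant equivalence relation which is an analytic subset of $\cT\times\cT$. Suppose there is a countable set $N\subset X$ containing every accumulation point of $S(\cC)\cap S(\cC')$, for all distinct classes $\cC,\cC'$. Then each $\cT_b$ meets only finitely many classes, and every class is open and closed in $\cT$.
\end{theorem}

Write $S_\gamma=S(\cC)$, where $\cC$ is the class of $\gamma$. This set has uncountably many accumulation points, so it determines the class. The map $\gamma\mapsto S_\gamma\in2^G$ is equivariant, and it is universally measurable because the relation is analytic. Put $Y=\{S_\gamma:\gamma\in\cT_c\}$. Our main task is to show that $Y$ is finite.

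\subsection{Walks and trees}
We use the usual local-to-global principle. Suppose $d_G(z_i,z_{i+1})\geq L\geq2R+5\delta$ and $(z_{i-1}|z_{i+1})_{z_i}\leq R$ for all $i$. Then for $i<j<k$,
\begin{equation}\label{eq:ltg}
d_G(z_i,z_j)\geq(L-2R-2\delta)(j-i),\qquad (z_i|z_k)_{z_j}\leq R+2\delta.
\end{equation}

Fix a large integer $m\geq10\delta$. A \emph{step} is an element of length $m$, and steps $s,s'$ are \emph{transverse} if $(s|s')\leq m/4$. A \emph{walk} is a sequence $(g_t)$ in which $g_t^{-1}g_{t-1}$ and $g_t^{-1}g_{t+1}$ are always transverse steps. By \eqref{eq:ltg} walks are quasi-geodesics, with $d_G(g_i,g_j)\geq m|i-j|/4$.

Each $\gamma\in\cT_c$ contains four points at mutual distances at least $c/3$. So, if $m$ is large enough, the geodesics between them provide four steps in $\Hull\gamma$ with mutual Gromov products at most $m/4-\delta$. Any step is transverse to at least three of these.

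A \emph{state} is a pair $(\gamma,s)$ with $\gamma\in\cT_c$ and $s$ a step. Each step $u\in\Hull\gamma$ transverse to $s$ defines a \emph{child} $(u^{-1}\gamma,u^{-1})$. We call children transverse if their steps are. Every state has three mutually transverse children.

A \emph{tree} at a state is obtained by choosing two transverse children, then two transverse children of each of these, and so on. Multiplying the steps maps the rooted binary tree into $\Hull\gamma$, sending the root to $1$ and embedded paths to walks. This map is injective, and its image has uncountably many accumulation points. Trees, together with their initial states, form a compact space, on which \emph{recentring} at either child of the root is continuous. We also use trees of finite depth.

\begin{lemma}\label{lem:prune}
For each $n\geq1$ there are sets $D_T(g)\subset G$ of size at most $Cn$, depending on $T\subset G$ and $g\in G$ in a Borel and equivariant way, with the following property. If $T$ has countably many accumulation points and $(g_0,\dots,g_{12n})$ is a walk in $T$, then $g_n\in D_T(g_0)$ or $g_{11n}\in D_T(g_{12n})$.
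\end{lemma}
\begin{proof}
Call two points of $T$ neighbours if their distance lies in $[3mn,12mn]$. In successive rounds, delete every point $g$ which does not have three remaining neighbours with mutual Gromov products at $g$ at most $mn$. If $g$ is deleted, let $D_T(g)$ be the set of points $g_n$, over all walks of length $12n$ from $g$ to a neighbour not deleted in an earlier round. Otherwise let $D_T(g)=\emptyset$.

When $g$ is deleted, it has at most two neighbours $z_1,z_2$ such that each remaining neighbour $z$ has $(z|z_i)_g>mn$ for some $i$. By \eqref{eq:ltg}, $D_T(g)$ lies within bounded distance of the initial segments of length $mn$ of the geodesics $[g,z_i]$. So $|D_T(g)|\leq Cn$.

Suppose some point is never deleted. By local finiteness, every surviving point has three surviving neighbours as above. However we arrive at it, two of them have Gromov product at most $mn+\delta$ with the previous point. By \eqref{eq:ltg}, $T$ then contains a quasi-isometrically embedded binary tree, and so has uncountably many accumulation points. Under our hypothesis, therefore, the neighbours $g_0$ and $g_{12n}$ are both deleted, and one is deleted no later than the other.
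\end{proof}

\subsection{The entropy argument}
Consider the compact space of pairs $(\gamma,(g_t)_{t\in\mathbb Z})$, where $\gamma\in\cT_c$ and $(g_t)$ is a walk in $\Hull\gamma$ with $g_0=1$. A \emph{spread process} is a probability measure on this space which is invariant under the shift
\[
(\gamma,(g_t))\mapsto(g_1^{-1}\gamma,(g_1^{-1}g_{t+1}))
\]
and has $\Prob(g_n=g)\leq2^{-n}$ for all $n\geq1$ and $g\in G$.

An \emph{$n$-sample} is a random triple $(S,\Theta,w)$, where $S\in Y$, $w=(g_0,\dots,g_{12n})$ is a walk in $S$ from $g_0=1$, and $\Theta$ is a set of at most $2^n$ elements containing $g_n$, such that
\begin{equation}\label{eq:sample}
\Ent(g_n\mid S,\Theta)\geq n-1,\qquad
\Ent(g_{12n}^{-1}g_{11n}\mid g_{12n}^{-1}S)\geq n/2 .
\end{equation}

\begin{lemma}\label{lem:coupling}
Fix a spread process. For each large $n$ there is $\eta>0$ with the following property. Suppose the walk of an $n$-sample has law within $\eta$, in total variation, of that of $(g_0,\dots,g_{12n})$ in the process. If $\gamma$ is drawn from the process independently of the sample, then $\Prob(S=S_\gamma)\geq\eta$.
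\end{lemma}
\begin{proof}
First consider the process. If $g_t\to x$ as $t\to\infty$, for a given $x\in X$, then there are at most $Cn$ possibilities for $g_n$. So this event has probability zero. The same holds as $t\to-\infty$, since $g_{-n}$ has the law of $g_n^{-1}$. Thus almost surely neither end of the walk lies in $N$.

Two classes containing a common half-walk with limit outside $N$ are equal. Hence, almost surely, $S_\gamma$ is a function of the past increments, and also a function of the future increments. The increments form a stationary process on a finite alphabet, of entropy rate $h$, say. The block $w=(g_0,\dots,g_{12n})$ has entropy $12nh+o(n)$. Its conditional entropy is $12nh$, given either all earlier or all later increments. Therefore
\begin{equation}\label{eq:info}
\Inf(w;S_\gamma)=o(n),\qquad \Inf(w;g_{12n}^{-1}S_\gamma)=o(n).
\end{equation}

Let $2^M$ be the number of steps, put $\epsilon=1/100M$, and take $n$ large. Given the sample, draw $S'$ from the law of $S_\gamma$ in the process conditioned on the value of $w$. If that value is impossible for the process, which has probability at most $\eta$, put $S'=\emptyset$. Write
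\[
S_+=g_{12n}^{-1}S,\qquad S'_+=g_{12n}^{-1}S',\qquad v=g_{12n}^{-1}g_{11n}.
\]
For a fixed channel with finite input alphabet, mutual information is continuous in the law of the input. So by \eqref{eq:info}, if $\eta\leq\epsilon$ is small then $\Inf(w;S')$ and $\Inf(w;S'_+)$ are at most $\epsilon n$. As $S'$ is independent of $(S,\Theta)$ given $w$, \eqref{eq:sample} yields
\[
\Ent(g_n\mid S,\Theta,S')\geq n-1-\epsilon n,\qquad
\Ent(v\mid S_+,S'_+)\geq n/2-\epsilon n .
\]

Let $\pi_1$ be the probability that $g_n\in D_{S\cap S'}(1)$, and $\pi_2$ the probability that $v\notin D_{S_+\cap S'_+}(1)$. Counting possible values bounds these two entropies from above by
\[
1+\log_2(Cn)+(1-\pi_1)n\quad\text{and}\quad 1+\log_2(Cn)+\pi_2Mn
\]
respectively. Thus $\pi_1\leq2\epsilon$ and $\pi_2\geq1/3M$.

If $w$ is possible for the process and $S\neq S'$, then Lemma~\ref{lem:prune} applies to $T=S\cap S'$. Hence $\Prob(S=S')\geq\pi_2-\pi_1-\eta\geq1/4M$. Finally, let $\pi_0>0$ be the least probability of a possible value of $w$ in the process. Each conditional law of $S_\gamma$ is at most $1/\pi_0$ times its unconditional law. So in the independent coupling $\Prob(S=S_\gamma)\geq\pi_0/4M$, and we may take $\eta$ smaller than this.
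\end{proof}

\subsection{Recurrent trees}
Given a tree at $(\gamma,s)$, label each vertex $g$ of its image by $g^{-1}S_\gamma\in Y$. The tree is \emph{recurrent} if there is a finite set of labels which is visited infinitely often by almost every ray, rays being chosen by fair coin tosses. Recentring preserves recurrence. Let $Y_0\subset Y$ be the set of labels occurring in recurrent trees.

\begin{lemma}\label{lem:recurrent}
Any non-empty set of trees which is invariant under recentring has a recurrent tree in its closure.
\end{lemma}
\begin{proof}
Recentring at a random child defines a Markov chain on the closure. By compactness and continuity it has an ergodic stationary measure. The two-sided stationary chain gives a spread process.

Let $\Theta$ be the $n$th level of the tree. Given the tree, $g_n$ is uniform on $\Theta$. Also $\Ent(g_{12n}^{-1}g_{11n})\geq n$. So by \eqref{eq:info}, $(S_\gamma,\Theta,w)$ is an $n$-sample for large $n$. By Lemma~\ref{lem:coupling}, two independent copies of $S_\gamma$ agree with positive probability, so its law has an atom. By ergodicity the chain almost surely visits this label infinitely often. Thus almost every tree is recurrent.
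\end{proof}

\begin{lemma}\label{lem:Y0}
The set $Y_0$ is finite.
\end{lemma}
\begin{proof}
Suppose not. Fix a finite set $F\subset Y$ and $\epsilon>0$.

\emph{Step 1:} We find a tree, a depth $t\geq1/\epsilon$, and a set $W$ of at least $2^{(1-\epsilon)t}$ vertices at depth $t$ which all have the same label, and whose proper ancestors have labels outside $F$.

Choose $t_1\geq1/\epsilon$ with $|F|\sum_{t\geq t_1}2^{-\epsilon t}<1/2$. The set $\{gS:S\in F,\ |g|\leq mt_1\}$ is finite, so some recurrent tree has its root label outside it. Let $F'$ be a finite set of labels witnessing recurrence, and choose $t_2\geq t_1$ with $|F'|\sum_{t\geq t_2}2^{-\epsilon t}<1/2$. Stop a random ray when it first visits $F$, or first visits $F'$ at a time at least $t_2$. It stops almost surely, and not before $t_1$. By the choice of $t_1,t_2$, for some time $t$ and some label it stops at that time and label with probability at least $2^{-\epsilon t}$. This gives $W$.

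\emph{Step 2:} Let $(g_0,\dots,g_t)$ be the walk to a uniformly random vertex of $W$, and extend it arbitrarily to a bi-infinite walk in the same hull. Recentre at a uniformly random time $i<t$. Take a weak limit of the resulting measures along an ultrafilter on the pairs $(F,\epsilon)$, for which $\epsilon\to0$ and $F$ eventually contains each finite subset of $Y$. The limit is shift invariant.

Fix $n$. We may restrict to $i\leq t-12n$, as this changes the law by $O(n/t)$. Let $S$ be the label at time $i$, let $w$ consist of the next $12n$ steps, and let $\Theta$ be the $n$th level of the recentred tree. We check that this is an $n$-sample when $\epsilon$ is small.

The $t$ binary choices made by the walk have total entropy at least $(1-\epsilon)t$. By the chain rule, the $n$ choices following time $i$ have entropy $n-o(1)$ as $\epsilon\to0$, given $i$ and the earlier choices. This gives the first inequality of \eqref{eq:sample}. By Pinsker's inequality these $n$ choices are conditionally uniform up to an average error $o(1)$, so the limit is a spread process.

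For the second inequality, cut the walk at all times in $[11n,t]$ lying in a given residue class modulo $n$. The group increments of the pieces determine $g_t$, and hence the walk. The first and last pieces have entropy $O(n)$. Since the final label is fixed, the label at a cut is determined by the later increments. Apply the chain rule backwards from time $t$, and sum over the residue classes. Writing $S_j$ for the label at time $j$, we get
\[
\sum_{j=12n}^{t}\Ent(g_j^{-1}g_{j-n}\mid S_j)\geq n(1-\epsilon)t-O(n^2).
\]
Forgetting $j$ can only increase conditional entropy, so the second inequality follows.

\emph{Step 3:} Take $n$ and $\eta$ from Lemma~\ref{lem:coupling} for the limit process. Only finitely many labels have probability at least $\eta/2$ in this process. Along the ultrafilter, $F$ contains them all and the lemma applies to our sample. But $S\notin F$, so $\Prob(S=S_\gamma)<\eta/2$, a contradiction.
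\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
For $S\in Y_0$ put $S^0=\{g\in S:g^{-1}S\in Y_0\}$. A recurrent tree at $(\gamma,s)$ lies in $S_\gamma^0$. Conversely, suppose a tree at $(\gamma,s)$ lies in $S^0$, with $S\in Y_0$. Then $S_\gamma\cap S$ has uncountably many accumulation points, so $S_\gamma=S$, and the tree is recurrent by Lemma~\ref{lem:Y0}.

Let $U_L$ be the set of states having a tree of depth $L$ inside $S^0$ for some $S\in Y_0$. We claim that, for large $L$, a state with two transverse children in $U_L$ lies in $U_L$. If not, take counterexamples $(\gamma_L,s)$ with $L\to\infty$. We may assume that $\gamma_L\to\gamma$, and that $s$, the two steps $u_1,u_2$ and the two sets $S_1,S_2\in Y_0$ are constant. By compactness, the corresponding children of $(\gamma,s)$ have infinite trees inside $S_1^0$ and $S_2^0$. Hence $u_1S_1=u_2S_2=S_\gamma$, and $(\gamma,s)$ has a recurrent tree. So $S_\gamma\in Y_0$ and $u_iS_i^0=S_\gamma^0\ni1$. The two trees at the children of $(\gamma_L,s)$ therefore combine to a tree inside $S_\gamma^0$, a contradiction.

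Fix a large $L$, and suppose some state is not in $U_L$. By the claim, at least two of its three mutually transverse children are not in $U_L$. So there is a tree all of whose states avoid $U_L$. By Lemma~\ref{lem:recurrent}, such trees accumulate on a recurrent tree, which lies in some $S^0$. A nearby tree has the same image up to depth $L$, so its initial state is in $U_L$, a contradiction.

Thus every state lies in every $U_L$, and so has an infinite tree inside some $S^0$. It follows that $Y=Y_0$ is finite. Moreover $\{\gamma\in\cT_c:S_\gamma=S\}$ is the set of $\gamma$ having a tree inside $S^0$, which is closed. Each $\cT_b$ is covered by finitely many translates of $\cT_c$, so the classes cut it into finitely many closed sets. The theorem follows.
\end{proof}

\section{Tight classes}\label{sec:tight}

\begin{definition}
A \emph{cost} is a function $\Psi:G\to[0,\infty]$ such that $\Psi(g)\to0$ as $g\to x$, for all but countably many $x\in X$. A \emph{chain} is a sequence $\gamma_0,g_1,\gamma_1,\dots,g_n,\gamma_n$ with $g_i\in\Hull\gamma_{i-1}\cap\Hull\gamma_i$. A set $\cC\subset\cK$ is \emph{$\Psi$-tight} if any two of its members are joined by chains in $\cC$ with $\sum_i\Psi(g_i)$ arbitrarily small. It is \emph{tight} if it is $\Psi$-tight for every cost $\Psi$.
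\end{definition}

A cost takes arbitrarily small values on the hull of any continuum. So a chain can be lengthened, by repeating a continuum, at arbitrarily small extra cost.

Singletons are tight, and a union of tight sets with a common member is tight. Hence the maximal tight subsets of a family $\cT$ partition it. From now on we call these the \emph{classes} of $\cT$. By \eqref{eq:accumulate}, two members with uncountable intersection lie in the same class.

\begin{proposition}\label{prop:classes}
If $\cT\subset\cK$ is closed and $G$-invariant, then its classes are open and closed, and finitely many of them meet each $\cT_b$.
\end{proposition}
\begin{proof}
Let $\cF$ be a non-empty countable set of costs, invariant under left translation. Partition $\cT$ into maximal sets which are $\Psi$-tight for all $\Psi\in\cF$. This partition is $G$-invariant. Two continua are equivalent exactly when they lie in a countable such set, as one sees by repeatedly adjoining chains. For a sequence of continua, tightness with respect to $\cF$ is a Borel condition, so the relation is analytic.

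Let $N$ be the union of the exceptional sets of the costs in $\cF$. If $S(\cC)\cap S(\cC')$ accumulates outside $N$, then $\cC\cup\cC'$ is tight for $\cF$, so $\cC=\cC'$. Thus Theorem~\ref{thm:finite} applies.

The partition is determined by its restriction to $\cT_c$, because consecutive members of a chain are carried into $\cT_c$ by $g_i^{-1}$. A compact metric space has countably many open and closed subsets, so only countably many partitions arise as $\cF$ varies. Choose one $\cF$ for each, and let $\cF_*$ be their union. Its partition refines all the others, so it is unchanged when the translates of any further cost are added to $\cF_*$. Its parts are therefore tight, and they are the classes of $\cT$.
\end{proof}

\section{Joining continua}\label{sec:join}

Until Section~\ref{sec:compute} we take $p=Q=\Confdim X>1$. Call $\cT\subset\cK$ \emph{thick} if it is closed and $G$-invariant, and each non-empty relatively open subset carries a diffuse measure. For $\cC\subset\cK$, let $\Lambda(\cC)$ be the closure of the union of its members.

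\begin{proposition}\label{prop:join}
Let $\cT$ be thick and $b>0$. There are $K,\lambda,E$ with the following property. Suppose $\gamma,\gamma'$ lie in a class $\cC$ of $\cT$, and $g\in\Hull_b\gamma\cap\Hull_b\gamma'$. Let $J(\gamma,\gamma',g)$ be the compact family of continua in $\Lambda(\cC)\cap\overline{B_\lambda(g)}$ which meet $\gamma$ and $\gamma'$, and contain a member of $\cC$ of diameter at least $r_g/\lambda$. Then $J(\gamma,\gamma',g)$ carries a measure with $E_K\leq E$.
\end{proposition}

Put $P_g(x)=(1+d(x,x_g)/r_g)^{-\kappa}$. By doubling, we can fix $\kappa$ so large that
\begin{equation}\label{eq:poisson}
\sum_{|g|=k}P_g(x)\leq C\quad\text{for all }k\text{ and }x.
\end{equation}
For a non-zero finite measure $\sigma$ on $X$, put $\Phi_\sigma(g)=(\int P_g\,d\sigma)^{1/p}$.

\begin{proof}
We may assume $b\leq c/2$. A \emph{gap} is a triple $(\alpha,\alpha',h)$ with $\alpha,\alpha'$ in the same class and $h\in\Hull_b\alpha\cap\Hull_b\alpha'$.

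\emph{Step 1: a compact family of costs.} Consider the functions
\[
\Psi_{\sigma,h}(u)=\frac{\Phi_\sigma(hu)}{\Phi_\sigma(h)}+\frac{r_{hu}}{r_h}\qquad(u\in G).
\]
Let $\zeta=h^{-1}$, and let $\nu$ be the probability measure proportional to $(h^{-1})_*(P_h\sigma)$. By \eqref{eq:base} and \eqref{eq:shadow} we have $P_{hu}(hy)/P_h(hy)\asymp a^{\kappa(\zeta|u)}P_u(y)$. Hence
\[
\Psi_{\sigma,h}(u)\preceq\Big(a^{\kappa(\zeta|u)}\int P_u\,d\nu\Big)^{1/p}+a^{2(\zeta|u)-|u|}.
\]
So these functions have compact closure $\mathcal P$ under pointwise convergence. Each $\Psi\in\mathcal P$ satisfies a bound of the same form, for some $\zeta\in G\cup X$ and some probability measure $\nu$. The right-hand side tends to zero as $u\to x$, unless $x=\zeta$ or $x$ is an atom of $\nu$. Thus $\Psi$ is a cost.

\emph{Step 2: finitely many ways to fill a gap.} By Proposition~\ref{prop:classes}, the quadruples $(\alpha,\alpha',\Psi,\zeta)$ with $(\alpha,\alpha',1)$ a gap, $\Psi\in\mathcal P$ and $\zeta\in G\cup X$ form a compact space. For each quadruple choose a chain from $\alpha$ to $\alpha'$ in their class, with group elements $u_1,\dots,u_n$, such that $n\geq2$ and $\sum\Psi(u_i)<1/2$.

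For $0<i<n$, choose a diffuse measure on members of the class so close to the $i$th continuum of the chain that $u_i,u_{i+1}$ lie in their $b$-hulls. By Lemma~\ref{lem:diffuse}(3) and conditioning, we may assume that its support is compact and consists of continua missing $\zeta$.

The same elements and measures serve for all nearby quadruples. Indeed, classes are open, the inequality is strict, and $u_1,u_n$ remain in the $b$-hulls of the end continua. Moreover $(\zeta'|y)$ is bounded, for $\zeta'$ near $\zeta$ and $y$ in the chosen continua. Pass to a finite subcover.

Given $\sigma$ and a gap $(\alpha,\alpha',h)$, apply this to $(h^{-1}\alpha,h^{-1}\alpha',\Psi_{\sigma,h},h^{-1})$ and translate by $h$. By \eqref{eq:shadow} and \eqref{eq:selfsim}, we obtain elements $h_1,\dots,h_n$ and measures $\mu_1,\dots,\mu_{n-1}$ with the following properties, where $C_1,K_1$ depend only on $\cT$ and $b$.
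\begin{enumerate}
\item[(a)] We have $2\leq n\leq C_1$, $d_G(h,h_i)\leq C_1$, and
\[
\sum_i\Phi_\sigma(h_i)\leq\tfrac12\Phi_\sigma(h),\qquad\sum_ir_{h_i}\leq\tfrac12r_h.
\]
\item[(b)] $E_{K_1}(\mu_i)\leq C_1$, and $\mu_i$ is supported on continua in $B_{C_1}(h)$.
\item[(c)] If $\alpha_0=\alpha$, $\alpha_n=\alpha'$, and each other $\alpha_i$ lies in the support of $\mu_i$, then every $(\alpha_{i-1},\alpha_i,h_i)$ is a gap.
\end{enumerate}
We say that $\alpha_1,\dots,\alpha_{n-1}$ are \emph{inserted} in the gap, and call the gaps in (c) its children.

\emph{Step 3: iteration.} Start from $(\gamma,\gamma',g)$ and fill gaps indefinitely. By (a) and (b) there is a uniform $\lambda$ such that, for each gap $(\alpha,\alpha',h)$, the ball $B_\lambda(h)$ meets $\alpha$ and $\alpha'$, and contains everything inserted in this gap or its descendants. Enlarging $\lambda$, the continua inserted in this gap have diameter at least $r_h/\lambda$.

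Let $\beta$ be the closure of the union of all inserted continua. After $j$ rounds, these continua form a sequence from $\gamma$ to $\gamma'$ in which consecutive terms are within $2^{1-j}\lambda r_g$ of each other. So $\beta$ is connected and meets $\gamma$ and $\gamma'$. Thus $\beta\in J(\gamma,\gamma',g)$, whatever choices are made.

\emph{Step 4: the length estimate.} Let $\ell$ be a $K$-test function as in \eqref{eq:test}, which we may assume non-zero. Choose a point $x_A$ in each set $A$, and run the construction with
\[
\sigma=\sum_jt_j\sum_{A\in\cA_j}\rho_j(A)^p\,\delta_{x_A}.
\]
This measure has mass at most $1$, so $\Phi_\sigma\leq1$.

Let $A^*$ be the open $(2\lambda\diam A)$-neighbourhood of $A$. Take $K=(4\lambda+1)K_1+4\lambda$, so that each family $\{A^*:A\in\cA_j\}$ is $K_1$-separated. Define
\[
\ell_h(\alpha)=\sum_jt_j\sum\{\rho_j(A):A\in\cA_j,\ \diam A\leq r_h,\ A^*\cap\alpha\neq\emptyset\}.
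\]
If $\alpha\subset B_{C_1}(h)$, only sets with $P_h(x_A)\succeq1$ contribute. So (b) and the inequalities of H\"older and Jensen give $\int\ell_h\,d\mu_i\preceq\Phi_\sigma(h)$. Choose each inserted continuum with $\ell_h(\alpha_i)\preceq\Phi_\sigma(h)$.

Suppose $A\in\cA_j$ meets $\beta$. As $A$ is open, it meets a continuum inserted in some gap, with group element $h$, say. There are three cases.
\begin{itemize}
\item If $\diam A\leq r_h$, then $A$ is counted in the $\ell_h$-length of that continuum.
\item If $\diam A>r_g$, then by separation $A$ is the only member of $\cA_j$ this large which meets $B_\lambda(g)$. Such sets contribute at most $1$ to $\ell(\beta)$ in total.
\item Otherwise, descend from the initial gap towards this one, and take the first gap whose element $h'$ has $r_{h'}<\diam A$. Its parent has an element $h''$ with $r_{h''}\geq\diam A$. Since $n\geq2$, one of the two continua of the gap at $h'$ was inserted in the parent. That continuum and $A$ both meet $B_\lambda(h')$, so $A$ is counted in its $\ell_{h''}$-length.
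\end{itemize}
Summing over all gaps and using (a),
\[
\ell(\beta)\leq1+C\sum_{\text{gaps}}\Phi_\sigma(h)\leq1+2C\Phi_\sigma(g)\leq1+2C.
\]
Lemma~\ref{lem:minimax} completes the proof.
\end{proof}

For a weight $\rho$ on $\cU_k$, let $\|\rho\|_g$ be the $\ell^p$-norm of its restriction to the balls meeting $\overline{B_\lambda(g)}$. By Lemma~\ref{lem:diffuse}(1) and H\"older's inequality, in the situation of Proposition~\ref{prop:join} we have
\begin{equation}\label{eq:join}
\min\{\ell_\rho(\beta):\beta\in J(\gamma,\gamma',g)\}\leq C(\cT,b)\,\|\rho\|_g .
\end{equation}

\section{The subgroup}\label{sec:subgroup}

Call $\cS\subset\cK$ \emph{saturated} if it is closed and $G$-invariant, and contains every continuum in $\Lambda(\cC)$ for each tight $\cC\subset\cS$. Such a family is closed under passing to subcontinua. Intersections of saturated families are saturated.

\begin{proposition}\label{prop:subgroup}
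There is a family $\cT$ which is minimal among saturated families carrying a diffuse measure. It is thick. For each class $\cC$ of $\cT$, the set $\Lambda(\cC)$ is connected, $\cC$ consists of all continua in $\Lambda(\cC)$, and the stabiliser of $\cC$ is quasiconvex with limit set $\Lambda(\cC)$.
\end{proposition}
\begin{proof}
The family $\cK$ is saturated, and carries a diffuse measure by Proposition~\ref{prop:exist}(3). If a saturated family $\cS$ carries one, then so does $\cS_c$, after translating and conditioning. By Lemma~\ref{lem:diffuse}(1), \eqref{eq:dual} and Proposition~\ref{prop:exist}(1), the compact set of measures on $\cS_c$ with $E_{K_0}\leq E_0$ is then non-empty. So Zorn's lemma gives a minimal such family $\cS$.

Let $\cT$ be the set of $\gamma\in\cS$ all of whose neighbourhoods in $\cS$ carry diffuse measures. It contains the support of every diffuse measure on $\cS$, so it is non-empty and thick. We prove the assertions about a class $\cC$ of $\cT$. Since each tight subset of $\cT$ lies in a class, they imply that $\cT$ is saturated, and hence that $\cT=\cS$. Write $Z=\Lambda(\cC)$; every continuum in $Z$ belongs to $\cS$.

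\emph{Step 1: any two points of $Z$ lie in a member of $\cC$.} Choose members of $\cC$ passing close to the two points, and small compact neighbourhoods $U,U'\subset\cC$ of them, contained in some $\cT_b$. Both carry diffuse measures. For large $K$, each $K$-test function is bounded by a fixed constant on some $\gamma\in U$, some $\gamma'\in U'$ and, by Proposition~\ref{prop:join}, some $\beta\in J(\gamma,\gamma',1)$. It is then bounded on $\gamma\cup\beta\cup\gamma'$.

By Lemma~\ref{lem:minimax}, there is a diffuse measure on the continua in $Z$ which contain a member of $U$ and a member of $U'$. A continuum in its support lies in $\cT$ and contains a member of $\cC$, so it lies in $\cC$. As $\cC$ is closed, the claim follows by taking limits.

Thus $Z$ is connected and $S(\cC)=\Hull Z$. For $g\in S(\cC)$, the class $g^{-1}\cC$ is one of the finitely many meeting $\cT_c$. So the stabiliser of $\cC$ has finitely many orbits in the quasiconvex set $\Hull Z$. It is therefore quasiconvex, with limit set $Z$.

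\emph{Step 2: every continuum $\alpha\subset Z$ lies in $\cC$.} Let $k$ be large, and take a maximal $a^{-k}$-separated subset of $\alpha$. For each of its points $x$, choose $g_x\in\Hull Z$ of length $k$ with $x\in B_C(g_x)$, and $\gamma_x\in\cC$ with $g_x\in\Hull\gamma_x$.

Given a $K$-test function, with $K$ large, Proposition~\ref{prop:join} for $(\gamma_x,\gamma_x,g_x)$ provides $\alpha_x\in\cC$ of bounded length, lying in $\overline{B_\lambda(g_x)}$, with diameter at least $a^{-k}/\lambda$. If $d(x,x')\leq2a^{-k}$, then $g_x\in\Hull_b\alpha_x\cap\Hull_b\alpha_{x'}$ with $b$ independent of $k$. Use the proposition again to join all such pairs. The union is a continuum in $Z$ within Hausdorff distance $Ca^{-k}$ of $\alpha$, and its length is bounded independently of the test function.

By Lemma~\ref{lem:minimax}, every neighbourhood of $\alpha$ in $\cS$ carries a diffuse measure, so $\alpha\in\cT$. Since $\Hull\alpha\subset S(\cC)$, the set $\cC\cup\{\alpha\}$ is tight, and so $\alpha\in\cC$.
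\end{proof}

\section{Bounding the modulus}\label{sec:bounded}

Fix $\cT$ as in Proposition~\ref{prop:subgroup}. We now use its minimality.

\begin{theorem}\label{thm:bounded}
The sequence $\Mod_Q(\cT_c,k)$ is bounded.
\end{theorem}

Suppose not, and take $\mu$ and $k_l$ from Proposition~\ref{prop:exist}(2). Limits in $l$, and the phrase ``almost all $l$'', refer to a fixed non-principal ultrafilter.

A sequence of weights $\rho_l$ on $\cU_{k_l}$ is \emph{tame} if there is $\zeta\in X$ with the following property: for each compact $F\subset X\setminus\{\zeta\}$, the $\ell^p$-norms of $\rho_l$ on the balls meeting $F$ have a finite limit. Placing mass $\rho_l(B)^p$ at the centre of each $B$ then gives measures which converge to a Radon measure on $X\setminus\{\zeta\}$. This has countably many atoms, so
\[
\Psi(g)=\lim_l\|\rho_l\|_g
\]
is a cost. Here $\|\cdot\|_g$ is the norm in \eqref{eq:join} for $b=c/4$.

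For a weight $\rho$ on any $\cU_j$ and $g\in G$, define a weight on $\cU_{k_l}$ by
\[
g^*\rho(B)=\sum_{B'\cap gB\neq\emptyset}\rho(B').
\]
Then $\ell_\rho(g\beta)\leq\ell_{g^*\rho}(\beta)$ for all $\beta$. As $g$ is bi-Lipschitz, $(g^*\rho_l)$ is tame whenever $(\rho_l)$ is.

Call $\alpha\in\cT$ \emph{short} if, for every tame sequence and all open sets $O,O'$ meeting $\alpha$, there are $\beta_l$ in the class of $\alpha$, meeting $O$ and $O'$, with $\lim\ell_{\rho_l}(\beta_l)=0$.

For short $\alpha$ and $g,g'\in\Hull\alpha$, we can arrange that $g,g'\in\Hull_{c/4}\beta_l$. It suffices to find two points of $\alpha$ which are $c/3$ apart after applying either of $g^{-1}$ and $g'^{-1}$. Suppose there are none, and take $y_1,y_2\in\alpha$ with $d(g^{-1}y_1,g^{-1}y_2)\geq c$. Then $g'^{-1}y_1$ and $g'^{-1}y_2$ are less than $c/3$ apart, and each point of $g'^{-1}\alpha$ is less than $c/3$ from one of them. This contradicts $g'\in\Hull\alpha$. More simply, we can instead arrange that $g\in\Hull_{c/4}\beta_l$ and that $\beta_l$ meets a given open set meeting $\alpha$.

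\begin{lemma}\label{lem:short}
Every member of $\cT$ is short.
\end{lemma}
\begin{proof}
The short continua form a closed $G$-invariant family $\cT'$. By minimality, it suffices to show that $\cT'$ carries $\mu$ and is saturated. Fix a tame sequence, with its point $\zeta$ and cost $\Psi$.

Let $\alpha$ lie in the support of $\mu$, and let $O,O'$ meet $\alpha$. The members of its class which meet $O$ and $O'$ and miss $\bar B(\zeta,r)$ form a relatively open set $U$. By Lemma~\ref{lem:diffuse}(3), $\mu(U)>0$ for small $r$. So $\Mod_Q(U,k_l)\to\infty$, and tameness and \eqref{eq:dual} give $\lim\min_U\ell_{\rho_l}=0$. Thus $\alpha$ is short.

Now let $\cC'\subset\cT'$ be tight, let $\cC$ be the class of $\cT$ containing it, and let $\alpha\subset\Lambda(\cC')$ be a continuum. Then $\alpha\in\cC$. Open sets $O,O'$ meeting $\alpha$ also meet members of $\cC'$. Join these by a chain in $\cC'$ with $n\geq1$ and $\sum\Psi(g_i)<\epsilon$. Replace each continuum of the chain by continua whose lengths tend to zero and which have the adjacent $g_i$ in their $c/4$-hulls, so that the first meets $O$ and the last meets $O'$. Join consecutive ones using \eqref{eq:join}. We obtain members of $\cC$ meeting $O$ and $O'$, with limiting length at most $C\epsilon$. As $\epsilon$ is arbitrary, $\alpha$ is short.
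\end{proof}

For a weight $\rho$, write $\Phi_\rho$ for $\Phi_\sigma$, where $\sigma$ has mass $\rho(B)^p$ at the centre of each $B$.

\begin{lemma}\label{lem:gain}
For all $b,\epsilon>0$ there is $n\geq 1$ with the following property. Let $\gamma,\gamma'$ lie in a class $\cC$, let $g\in S(\cC)\cap\Hull_b\gamma\cap\Hull_b\gamma'$, and let $\rho$ be a weight on $\cU_{|g|+n}$. Then some $\beta\in\cC$ meets $\gamma$ and $\gamma'$, has $g\in\Hull_{c/4}\beta$, and satisfies $\ell_\rho(\beta)\leq\epsilon\Phi_\rho(g)$.
\end{lemma}
\begin{proof}
Otherwise there is a counterexample $(\cC_l,\gamma_l,\gamma_l',g_l,\rho_l)$ for each $n=k_l$, normalised so that $\Phi_{\rho_l}(g_l)=1$. Let $\zeta=\lim g_l^{-1}\in G\cup X$. For compact $F\subset X\setminus\{\zeta\}$ and almost all $l$, the element $g_l$ maps a fixed neighbourhood of $F$ into $B_{C(F)}(g_l)$, by \eqref{eq:shadow}. On that ball $P_{g_l}\succeq1$ and \eqref{eq:selfsim} applies. So $(g_l^*\rho_l)$ is tame; let $\Psi$ be its cost.

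For almost all $l$, $g_l^{-1}\cC_l$ is a fixed class $\cC$. The continua $g_l^{-1}\gamma_l$ and $g_l^{-1}\gamma'_l$ converge to some $\gamma,\gamma'\in\cC$. Choose $h\in\Hull\gamma$ and $h'\in\Hull\gamma'$ with $\Psi(h)+\Psi(h')$ very small.

The continuum $\Lambda(\cC)$ is short, and its hull contains $1,h,h'$. So there are $\beta_l,\beta'_l\in\cC$, with $g_l^*\rho_l$-lengths tending to zero, such that $h,h'\in\Hull_{c/4}\beta_l$ and $1,h\in\Hull_{c/4}\beta'_l$. Use \eqref{eq:join} to join $\beta_l$ to $\beta'_l$ and to $g_l^{-1}\gamma_l$ at $h$, and to $g_l^{-1}\gamma_l'$ at $h'$. The union of $\beta_l$, $\beta_l'$ and the three joining continua has limiting length at most $C(\Psi(h)+\Psi(h'))<\epsilon$. Translating it by $g_l$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Take a class $\cC$ such that $Z=\Lambda(\cC)$ has diameter at least $c$. For large $k$ and each $B\in\cU_k$ meeting $Z$, choose $g_B\in\Hull Z$ of length $k$ with $B\subset B_C(g_B)$. Each element is chosen boundedly often, and $d_G(g_B,g_{B'})\leq C$ if $B\cap B'\neq\emptyset$. So there is $b\leq c/4$, independent of $k$, such that $g_{B'}\in\Hull_{c/4}\beta$ implies $g_B\in\Hull_b\beta$ for such pairs. Take $n$ from Lemma~\ref{lem:gain} for this $b$ and a small $\epsilon$.

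Given a weight $\rho$ on $\cU_{k+n}$, put $\rho'(B)=\Phi_\rho(g_B)$ if $B\in\cU_k$ meets $Z$, and $\rho'(B)=0$ otherwise. By \eqref{eq:poisson}, $\|\rho'\|_p\leq C\|\rho\|_p$.

Let $\alpha\in\cC$. For each $B$ meeting $\alpha$, Lemma~\ref{lem:gain} with $\gamma=\gamma'=Z$ and $g=g_B$ gives a continuum $\beta_B$. Use the lemma again to join $\beta_B$ to $\beta_{B'}$ whenever $B\cap B'\neq\emptyset$. The union $\alpha'\in\cC$ satisfies
\[
\ell_\rho(\alpha')\leq C\epsilon\,\ell_{\rho'}(\alpha),\qquad\diam\alpha'\geq\diam\alpha-Ca^{-k},
\]
with $C$ independent of $\epsilon$, $n$ and $k$.

Choose $\epsilon$ with $C^2\epsilon\leq1/2$, and iterate, starting from $\alpha=Z$ at a large level $k_0$. By \eqref{eq:dual},
\[
\Mod_Q(\cK_{c/2},k_0+jn)^{1/Q}\succeq2^j\quad\text{for all }j.
\]
On the other hand, for $p'>Q$, H\"older's inequality and Theorem~\ref{thm:kkc} give $\Mod_Q(\cK_{c/2},k)\leq|\cU_k|^{1-Q/p'}$ for large $k$. Since $|\cU_k|$ grows at most exponentially, this is a contradiction when $p'$ is close to $Q$.
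\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be the stabiliser of a class $\cC$ of $\cT$, and let $Z=\Lambda(\cC)=\Lambda H$. Then $Z$ is quasisymmetric to $\bdry H$. It is connected, and hence linearly connected \cite{BoK05b}. So a continuum in $Z$ joining two sets can be replaced by a path in its $a^{-k}$-neighbourhood. By doubling, the moduli in Definition~\ref{def:clp} for $Z$ are therefore comparable to those of the corresponding families of continua in $Z$, computed with $\cU_k$.

Let $A,A'\subset Z$ be disjoint continua with $a^{-k}\leq r=\diam A\leq\diam A'$, and let $\Delta=d(A,A')/r$. Both lie in $\cC$. Choose $g\in\Hull A$ with $r_g\asymp r$. If $\Delta\leq t$, then $g\in\Hull_{b(t)}A'$, so \eqref{eq:join} bounds the modulus from below in terms of $t$.

For the upper bound, let $x\in Z$ and $s\geq a^{-k}$. A continuum in $Z$ crossing the annulus $\{s\leq d(x,\cdot)\leq2s\}$ has a subcontinuum in it of diameter at least $s$. By Lemma~\ref{lem:rescale} and Theorem~\ref{thm:bounded}, such continua have an admissible weight of bounded norm, supported on the balls meeting the annulus.

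If $\Delta$ is large, take $x\in A$ and average these weights over the radii $s=8^jr$ with $j\geq0$ and $2s\leq\Delta r$. The supports are disjoint, so the modulus is at most $C(\log\Delta)^{1-Q}$. For the remaining values of $\Delta$, cover $A$ by $C(\Delta)$ balls of radius $\Delta r/4$ centred on $A$. If $\Delta r/4\geq a^{-k}$, add the weights for the surrounding annuli. Otherwise, give weight $1$ to the at most $C(\Delta)$ balls of $\cU_k$ meeting $A$. This proves (2).

By (2) and Theorem~\ref{thm:kkc} applied to $H$, we have $\Confdim\bdry H\geq Q$. Quasiconvexity gives the reverse inequality, proving (1).

If $g\notin H$, then $Z$ and $gZ$ lie in different classes, so their intersection is countable. Finally, suppose a countable set disconnects $Z$. Then it contains a closed set whose complement in $Z$ is the union of two disjoint non-empty open sets. The members of $\cC$ meeting both of these form a non-empty open subset of $\cT$, which carries a diffuse measure. This contradicts Lemma~\ref{lem:diffuse}(3), and (3) follows.
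\end{proof}

\section{Computability of conformal dimension}\label{sec:compute}

From a finite presentation of a hyperbolic group one can compute a thin triangles constant \cite{Pap96} and the ShortLex automatic structure \cite{Eps92}, and decide whether the group is virtually free \cite{DG08}. One can also enumerate its quasiconvex subgroups with quasiconvexity constants \cite{Kap96}, and hence with finite presentations.

Infinite virtually free groups have conformal dimension $0$, and all other infinite hyperbolic groups have $Q\geq1$ \cite[Theorem 3.4.6]{MT10}. So for Theorem~\ref{thm:computable} it suffices to give two tests for each rational $p>1$. The first should certify $Q\leq p$, and halt whenever $Q<p$. The second should certify $Q\geq p$, and halt whenever $Q>p$. We then run all the tests in parallel.

\subsection{Crossings in the Cayley graph}
In this section $\delta\geq1$ is an integer such that geodesic triangles are $\delta$-thin, and $D=10\delta$. Let $\Gamma_k$ be the graph on the elements of length $k$ in which elements at distance at most $D$ are adjacent. For $u\in\Gamma_{k+n}$, let $\bar u\in\Gamma_k$ be its ShortLex prefix. By thinness,
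\begin{equation}\label{eq:prefix}
d_G(u,v)\leq2n\quad\Longrightarrow\quad d_G(\bar u,\bar v)\leq\delta .
\end{equation}
The vertices of $\Gamma_k$ on rays from $1$ to a continuum span a connected subgraph, its \emph{trace}. Each $u$ lies on a bi-infinite geodesic, so we may choose $x_u$ such that a ray to $x_u$ is within $2\delta$ of $u$ at time $|u|$.

For $g\in\Gamma_k$ put $V_n(g,R)=\{u\in\Gamma_{k+n}:d_G(\bar u,g)\leq R\}$. We always take $n\geq5D$. An \emph{$n$-crossing at $g$} is a connected subgraph of $V_n(g,4D)$ which meets $V_n(g,D)$ and leaves $V_n(g,3D)$. By \eqref{eq:prefix}, any connected subgraph with the last two properties contains a crossing, and every crossing has two vertices more than $2n$ apart.

Define the modulus of a family of subgraphs using weights on vertices. Let $m_p(n)$ be the maximum over $g$ of the $p$-modulus of the $n$-crossings at $g$.

For fixed $n$ and $R$, there are finitely many configurations, up to translation, formed by $V_n(g,R)$, its prefix map, and the neighbours of $g$. Those which occur with $|g|\geq k_0$ can be listed, since their occurrence is a first-order statement about the automatic structure. So the moduli in the tests below can be computed to any precision.

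\begin{lemma}\label{lem:crossing}
If $p>Q$ then $m_p(n)\to0$. If $\liminf m_p(n)=0$ then $p\geq Q$.
\end{lemma}
\begin{proof}
The points $x_u$ of a crossing at $g$ lie in $B_C(g)$, and adjacent ones are within $Cr_u$ of each other. For large $n$ they form a set of diameter $\succeq r_g$. Let $\diam'$ refer to a quasisymmetric Ahlfors regular metric of dimension $Q'<p$. The weights $C\diam'B_C(u)/\diam'B_C(g)$ are admissible and have bounded $\ell^{Q'}$-norm. They tend to zero as $n\to\infty$, uniformly in $u$ and $g$. This gives the first claim.

For a large fixed $k_0$, the trace in $\Gamma_{k_0+n}$ of each member of $\cK_c$ contains a crossing at some vertex of $\Gamma_{k_0}$. Hence $\Mod_p(\cK_c,k_0+n)\preceq m_p(n)$, and Theorem~\ref{thm:kkc} gives the second claim.
\end{proof}

\subsection{The two tests}
Let $N(R)$ be the number of elements of length at most $R$.

\begin{proof}[Proof of Theorem~\ref{thm:computable}]
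\emph{The upper test.} Search for $n$ with $N(4D)^pm_p(n)<1$. By Lemma~\ref{lem:crossing} this halts if $p>Q$.

An $(n+n')$-crossing at $g$ projects to an $n$-crossing at $g$. The projection has diameter more than $10D$, so the original crossing contains an $n'$-crossing at each vertex $v$ of the projection. If $\rho_g$ and $\rho_v$ are optimal weights, then $\sum_v\rho_g(v)\rho_v$ is therefore admissible. At most $N(4D)$ of its terms are non-zero at any vertex, so
\[
m_p(n+n')\leq N(4D)^p\,m_p(n)\,m_p(n').
\]
Thus if the test halts, then $m_p(jn)\to0$, and so $Q\leq p$.

\emph{The lower test.} Search for a quasiconvex subgroup $H$ and integers $k_0$ and $n,R\geq5D$ as follows; all notation now refers to a Cayley graph of $H$. For every $g\in H$ with $|g|\geq k_0$, we require each of these families to have $p$-modulus greater than $M=2^pN(R)$:
\begin{enumerate}
\item[(a)] the $n$-crossings at $g$;
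\item[(b)] the paths in $V_n(g,R)$ joining any given $n$-crossing at $g$ to any given $n$-crossing at a neighbour of $g$.
\end{enumerate}

Suppose the test halts. Given a weight $\rho$ on $\Gamma_{k+n}$, with $k\geq k_0$, let $\rho'(g)$ be its $\ell^p$-norm on $V_n(g,R)$. Then $\|\rho'\|_p\leq N(R)^{1/p}\|\rho\|_p$. Given a connected $\alpha\subset\Gamma_k$, choose a crossing at each of its vertices by (a), and join these along a spanning tree by (b). We get a connected $\alpha'\subset\Gamma_{k+n}$ which meets $V_n(g,D)$ for every $g\in\alpha$, with
\[
\ell_\rho(\alpha')\leq2M^{-1/p}\ell_{\rho'}(\alpha)=N(R)^{-1/p}\ell_{\rho'}(\alpha).
\]

Iterate this $j$ times, starting from a fixed crossing in $\Gamma_{k_0+n}$, which has vertices $u,v$ more than $10D$ apart. By \eqref{eq:prefix} and induction, the resulting graph has prefixes within $D+\delta$ of both $u$ and $v$. So it contains a $jn$-crossing at some vertex of $\Gamma_{k_0+n}$. Its length is at most $C\|\rho\|_p$, with $C$ independent of $j$. Hence $m_p(jn)$ is bounded below. The spheres of $H$ have unbounded size, so $H$ is non-elementary, and Lemma~\ref{lem:crossing} gives $p\leq\Confdim\bdry H\leq Q$.

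Conversely, let $1<p<Q$, and let $H$ be the subgroup constructed for Theorem~\ref{thm:main}. Diffuseness is invariant under quasisymmetries, so by Proposition~\ref{prop:subgroup} the family of all continua in $\bdry H$ is thick for the exponent $Q$. It has a single class, since it contains $\bdry H$ itself. We may thus apply Proposition~\ref{prop:join} to the group $H$.

Consider two crossings as in (b), with $n$ large. By linear connectivity, the points $x_u$ of each lie on a continuum within $Ca^{-n}r_g$ of them. Both continua have $g$ in their $b$-hulls, for a uniform $b$. Let $\mu$ be the measure which joins them. Extend a $\mu$-random continuum by two arcs of diameter at most $Ca^{-n}r_g$ to reach points $x_u,x_{u'}$ of the two crossings, and take its trace together with $u$ and $u'$. This is a connected subgraph joining the crossings inside $V_n(g,R)$, with $R$ independent of $n$ and $g$.

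It contains a given vertex $v$ with probability at most $\theta_\mu(B_C(v))$. Let $q_0<q$ be the exponents conjugate to $Q$ and $p$. By Lemma~\ref{lem:diffuse}(1) and (2),
\[
\sum_v\theta_\mu(B_C(v))^{q}\preceq\max_v\theta_\mu(B_C(v))^{q-q_0}\preceq n^{-(q-q_0)/q_0}.
\]
By duality, the moduli in (b) tend to infinity with $n$, uniformly in $g$ and the crossings.

For (a), if $k_0$ is large then connectedness gives a point $y\in B_C(g)$ whose rays are at least $10D$ from $g$ at time $|g|$. Take continua containing $x_g$ and $y$, with diameters a small fixed multiple of $r_g$, and join them in the same way. The traces contain crossings at $g$, and the same estimate applies. So the test halts.
\end{proof}

\end{document}
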